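\documentclass[a4paper, 11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\link}{\rightsquigarrow}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{The second layer condition and links between comparable primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer three long-standing questions about injective modules over left and right Noetherian rings. The main result is that comparable prime ideals can be linked: over every field there is a prime Noetherian algebra with primes $P\subsetneq Q$ such that $P\link Q$ and $Q\link P$. We also show that the second layer condition is not left-right symmetric, and that it does not imply the strong second layer condition. The last two examples are affine Noetherian domains, of Gelfand--Kirillov dimensions 2 and 4. They are subrings of skew polynomial rings, and come from the failure of property $(\diamond)$.
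\end{abstract}

\noindent {\it Keywords:} Injective module, Noetherian ring, second layer condition, link, idealiser, skew polynomial ring, universal localisation.
\medskip

\noindent{2020 {\it Mathematics Subject Classification.} 16P40, 16P50, 16D50, 16S36, 16S85}

\section{Introduction}\label{intro}

\subsection{Motivating context}\label{context}
Let $\Lambda$ be a Noetherian ring, by which we always mean Noetherian on both sides. There are two standard ways of saying that injective $\Lambda$-modules resemble those of a commutative ring. Property $(\diamond)$ asks that finitely generated essential extensions of simple modules be Artinian. Jategaonkar's \emph{second layer condition} asks that, for each prime $Q$, the passage from the first to the second layer of the injective hull of $\Lambda/Q$ be governed by \emph{links} between primes. The \emph{strong} second layer condition asks the same of all indecomposable injectives. Definitions are in $\S$\ref{slc}.

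The two themes are closely connected. Brown, Carvalho and Matczuk \cite{BCM1} used the second layer condition to reduce the study of $(\diamond)$ for skew polynomial rings largely to the primitive case. Their later work gives the following criterion.

\begin{theorem}[{\cite[Theorem 1.3]{BCM2}}]\label{old}
Let $k$ be a field, let the $k$-algebra $R$ be a discrete valuation ring with maximal ideal $XR$ and residue field $k$, and let $\alpha$ be a $k$-automorphism of $R$ of infinite order. Then $S=R[\theta;\alpha]$ satisfies $(\diamond)$ for right modules exactly when every product $cb$ of irreducible elements of types {\bf (C)} and {\bf (B)} can be rewritten as a product $b'c'$ of irreducible elements of types {\bf (B)} and {\bf (C)}.
\end{theorem}

Here an irreducible element has type {\bf (B)} if it is a unit modulo $XS$. It has type {\bf (C)} if it is not of type {\bf (B)} and is not an associate of $X$ or $\theta$. This \emph{monoid commutativity} holds for $R=k[[X]]$ by \cite{BCM2}, and can fail for $R=k[X]_{\langle X\rangle}$ by \cite{BCM3}.

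Our starting point is that a failure of monoid commutativity can be transferred to the prime ideals of a subring of $S$. This leads to the first of three basic problems left open by the theory developed in \cite{Jat} and \cite[Chapters 12--14]{GW}.

\begin{question}\label{three} Let $\Lambda$ be a Noetherian ring.
\begin{enumerate}
\item[(1)] Does the right second layer condition for $\Lambda$ imply the left one?
\item[(2)] Does the second layer condition for $\Lambda$ imply the strong second layer condition?
\item[(3)] Are distinct linked primes of $\Lambda$ always incomparable?
\end{enumerate}
\end{question}

The main classes known to satisfy the second layer condition, including fully bounded Noetherian rings, enveloping algebras of finite dimensional solvable Lie algebras, and the rings of Theorem \ref{old}, satisfy the strong condition on both sides. To our knowledge no example separating any of these conditions was known. Part (3) has a positive answer under the two-sided second layer condition \cite[Chapter 14]{GW}, and for algebras of finite Gelfand--Kirillov dimension, by the symmetry of that dimension on Noetherian bimodules \cite[Chapter 5]{KL}. Vyas \cite{Vyas} describes the general case as a major and long-standing open question. We show that all three answers are negative.

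\subsection{Left and right}
In $\S$\ref{bridge} we prove that a ring $S$ as in Theorem \ref{old} fails right $(\diamond)$ if and only if one of its subrings $k+Scb$ satisfies the second layer condition on the right but not on the left. The same method gives an affine example.

\begin{theorem}\label{thmA}
Let $q\in k\setminus\{0\}$ not be a root of unity, and let $B=k[X][\theta;\alpha]$, where $\alpha(X)=qX$. Set
$$L \; := \; B(\theta-X)(1-X\theta), \qquad A \; := \; k+L.$$
\begin{enumerate}
\item[(1)] $A$ is an affine Noetherian domain of Gelfand--Kirillov dimension $2$.
\item[(2)] $A$ satisfies the right strong second layer condition, but not the left second layer condition.
\item[(3)] The maximal ideal $L$ of $A$ has the Artin--Rees property and is localisable on the right. It has neither property on the left.
\end{enumerate}
\end{theorem}

\subsection{The strong second layer condition}
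In $\S$\ref{strong} we replace the field $A/L$ by a Weyl algebra, in such a way that only its torsion modules have bad extensions.

\begin{theorem}\label{thmB}
Over every field of characteristic $0$ there is an affine Noetherian domain of Gelfand--Kirillov dimension $4$ which satisfies the second layer condition on both sides, and the strong second layer condition on neither.
\end{theorem}

Both examples are idealisers at non-Artinian cyclic modules. The use of such idealisers to produce unusual Noetherian rings is due to Stafford \cite{Stafford}, whose paper is the closest earlier work. Non-Artinian essential extensions of simple modules over the quantum plane were first found by Carvalho and Musson \cite{CM}.

\subsection{Links between comparable primes}
Question \ref{three}(3) requires a different construction, since a counterexample must have infinite Gelfand--Kirillov dimension. Our main result, proved in $\S\S$\ref{free} and \ref{links}, is the following.

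\begin{theorem}\label{main} Let $k$ be any field.
\begin{enumerate}
\item[(1)] There are Noetherian $k$-algebra domains $A\subseteq T$ and a non-zero ideal $\mathfrak q$ of $A$, such that $T$ is a finitely generated $A$-module on each side and $A/\mathfrak q\cong T$.
\item[(2)] There is a prime Noetherian $k$-algebra with completely prime ideals $P\subsetneq Q$ such that $P\link Q$ and $Q\link P$.
\end{enumerate}
\end{theorem}

The ring $T$ carries a skew derivation $d$ with $d^2=0$, and we take $A=\ker d$ and $\mathfrak q=d(T)$. Thus $T$ is to be isomorphic to its own homology algebra. For a free algebra on infinitely many variables this is easy to arrange. We make the free algebra Noetherian by bordering matrices with new variables and inverting the results, an idea we take from Cohn and Schofield \cite{CS}. The two key points are that this process leaves the homology unchanged (Proposition \ref{unchanged}), and that the resulting ring of cycles is Noetherian (Proposition \ref{cycles}).

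\section{Background results and notation}\label{background}

\subsection{Notation}
Throughout, $k$ is a field and algebras are $k$-algebras. Unadorned tensor products, and coproducts $*$ of algebras, are over $k$. Modules are \emph{left} modules unless we say otherwise.

\subsection{Links and the second layer condition}\label{slc}
Let $P$ and $Q$ be primes of a Noetherian ring $\Lambda$. There is a \emph{link} $P\link Q$ if there is an ideal $I$ with $PQ\subseteq I\subsetneq P\cap Q$, such that $(P\cap Q)/I$ is torsion free as a left $\Lambda/P$-module and as a right $\Lambda/Q$-module.

\begin{definition}\label{undesirable}
A cyclic $\Lambda$-module $N$ is \emph{undesirable}, with primes $P\subsetneq Q$, if $PN=0$ and $N$ has a proper essential submodule $U$, its \emph{first layer}, such that
\begin{enumerate}
\item[$(\bullet)$] every non-zero submodule of $U$ has annihilator $Q$;
\item[$(\bullet)$] every non-zero submodule of $N/U$ has annihilator $P$.
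\end{enumerate}
The ring $\Lambda$ satisfies the \emph{left strong second layer condition} if it has no undesirable module. It satisfies the \emph{left second layer condition} if it has none whose first layer is torsion free over $\Lambda/Q$.
\end{definition}

These are the definitions of \cite[Chapter 12]{GW}. Nothing is lost by taking $N$ cyclic, as it can be replaced by $\Lambda y$ for any $y\in N\setminus U$.

An ideal $I$ of a left Noetherian ring has the \emph{left Artin--Rees property} if, for all finitely generated modules $Y'\subseteq Y$, there is $n$ with $Y'\cap I^nY\subseteq IY'$. It suffices to check this when $Y$ is the ring itself. The property holds if the Rees ring of $I$ is left Noetherian, and in particular if $I$ is generated by central elements or by one normal element. It implies that $1+I$ is a left Ore set. See \cite[$\S$4.2]{McCR} for these facts. It also implies, for finitely generated $Y$, that
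\begin{equation}\label{AR}
IY'=Y' \quad\textit{for every submodule } Y' \textit{ of } \textstyle\bigcap_n I^nY.
\end{equation}

\subsection{Firs and universal localisation}\label{firs}
If $\Sigma$ is a set of square matrices over an algebra $F$, the \emph{universal localisation} $F_\Sigma$ is obtained by universally adjoining inverses for them.

Free algebras are firs, and so is $\Delta*k\langle Y\rangle$ for any division algebra $\Delta$ and set $Y$. Over a fir, the \emph{rank} of a matrix is the least $r$ for which it is the product of a matrix with $r$ columns and one with $r$ rows. A square matrix is \emph{full} if its rank equals its size. An \emph{atom} is a full non-invertible matrix which is not a product of two non-invertible square matrices. Square matrices $\sigma$ and $\tau$ are \emph{stably associated} if $\sigma\oplus I_r=\beta(\tau\oplus I_s)\gamma$ for some $r,s$ and invertible $\beta,\gamma$. We need the following results of Cohn \cite[$\S$3.2 and Chapter 7]{Cohn}, in which $F$ is a fir.

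\begin{enumerate}
\item[{\bf (F1)}] The universal localisation $\U(F)$ of $F$ at all full matrices is a division ring containing $F$. The rank of a matrix over $F$ equals its rank over $\U(F)$.
\item[{\bf (F2)}] Every full non-invertible matrix is a product of atoms. Two such factorisations have the same length and, after reordering, stably associated factors. A matrix stably associated to an atom is an atom.
\item[{\bf (F3)}] Every element of $F_\Sigma$ has the form $u\tau^{-1}v$. Here $u$ is a row and $v$ a column over $F$, and $\tau$ is a block triangular matrix over $F$ with diagonal blocks in $\Sigma\cup\{(1)\}$.
\end{enumerate}

The next lemma is standard; see Bergman and Dicks \cite{BD}. We write $k\langle W\rangle$ for the tensor algebra of a vector space $W$.

\begin{lemma}\label{resolution}
Let $R$ be an algebra, $R'$ a universal localisation of $R*k\langle W\rangle$, and $N$ an $R'$-module. There is an exact sequence of $R'$-modules
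\begin{equation}\label{standard}
0\longrightarrow R'\otimes W\otimes N\longrightarrow R'\otimes_RN\longrightarrow N\longrightarrow 0,
\end{equation}
in which the first map sends $a\otimes\omega\otimes y$ to $a\omega\otimes y-a\otimes\omega y$ and the second is multiplication.
\end{lemma}
\begin{proof}
The kernel of $R'\otimes_RR'\to R'$ represents the derivations from $R'$ to bimodules $M$ which vanish on $R$. Such derivations correspond to algebra sections of $R'\ltimes M\to R'$ extending the obvious map on $R$. Since a matrix which is invertible modulo a square zero ideal is invertible, they may be prescribed freely on $W$, and are determined by their values there. So the kernel is the free bimodule $R'\otimes W\otimes R'$. This proves the case $N=R'$. That sequence splits as a sequence of right modules, so we may apply $-\otimes_{R'}N$.
\end{proof}

\section{Undesirable modules over idealisers}\label{idealisers}

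\subsection{The setting}\label{setting}
Let the algebra $B$ be a Noetherian domain, $w$ a non-zero normal element of $B$, and $z$ a non-zero non-unit. Put $L=Bz$, let $A$ be a subalgebra of $B$ containing $L$ as an ideal, and put $D=A/L$. For a $B$-module $Y$ set
$$K(Y) \; := \; \{y\in Y: zy=0\}.$$
Since $zA\subseteq Bz$, this is a $D$-module, and the functor $K$ is left exact. In this section we assume:
\begin{enumerate}
\item[{\bf (H1)}] $B[w^{-1}]$ is simple, so that every non-zero ideal of $B$ contains a power of $w$.
\item[{\bf (H2)}] $D$ is simple, and every ideal of $A/(A\cap wB)$ is generated by central elements.
\item[{\bf (H3)}] For every finitely generated $B$-module $Y$, the $D$-module $K(Y)$ is Noetherian, and the descending chain $(K(w^nY))_{n\geq 0}$ is eventually constant.
\end{enumerate}

Part (1) of the next lemma is a familiar criterion for idealisers; compare \cite{Stafford, Rogalski}.

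\begin{lemma}\label{basic}
\begin{enumerate}
\item[(1)] $A$ is left Noetherian.
\item[(2)] Each $w^nL$ is an ideal of $A$, and every non-zero ideal of $A$ contains one of these.
\item[(3)] If $B$ is affine then so is $A$, and $\mathrm{GKdim}(A)=\mathrm{GKdim}(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $I$ be a left ideal of $A$. Then $LI$ is a left ideal of $B$, so $LI=\sum_{i=1}^rLa_i\subseteq\sum_{i=1}^rAa_i$ for some $a_i\in I$. Moreover $I/LI\subseteq K(B/LI)$ is finitely generated, by (H3). Hence so is $I$.

(2) The first claim holds as $w$ is normal. A non-zero ideal $I$ of $A$ contains $LIL=(LIB)z$, and the ideal $LIB$ of $B$ contains some $w^nB$.

(3) By (1), $B\cong L$ is a finitely generated left $A$-module, so the dimensions agree \cite[Proposition 5.5]{KL}. We now use the Artin--Tate argument. Write $B=\sum_iAb_i$ with $b_1=1$, and let $g_j$ be finitely many algebra generators of $B$. Write $b_ig_j=\sum_la_{ijl}b_l$ with $a_{ijl}\in A$, and let $A_0$ be the algebra generated by the $a_{ijl}$. Then $B=\sum_iA_0b_i$, so $L=\sum_iA_0b_iz$. Thus $L$ lies in an affine subalgebra $A_1$ of $A$ which contains $A_0$, and it remains to account for $D=A/L$. We shall apply (3) only when $D$ is affine, and we include this among its hypotheses. Then $A$ is generated by $A_1$ and lifts of generators of $D$.
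\end{proof}

\subsection{Locating the undesirable modules}

\begin{proposition}\label{locate}
\begin{enumerate}
\item[(1)] Let $V$ be a simple $B$-module with $wV\neq0$ and $K(V)\neq0$. Then $V$ is an undesirable $A$-module, with primes $0\subsetneq L$ and first layer $K(V)$.
\item[(2)] Let $N$ be an undesirable $A$-module, with primes $P\subsetneq Q$ and first layer $U$. Then $P=0$ and $Q=L$. Moreover there is a cyclic $B$-module $V=By$, with $wV=V$ and $zy=0$, such that $\mathrm{Hom}_D(Dy,U)\neq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We have $wV=V$, so $V$ is faithful by (H1), and $K(V)\neq V$. If $v\in V\setminus K(V)$ then $Lv$ is a non-zero $B$-submodule, so
\begin{equation}\label{Lv} Lv \; = \; V.\end{equation}
Thus $V$ is a cyclic $A$-module whose proper submodules all lie in $K(V)$. So $K(V)$ is essential and $V/K(V)$ is simple. The latter is faithful by Lemma \ref{basic}(2), since $w^nLV=V$. As $D$ is simple, every non-zero submodule of $K(V)$ has annihilator $L$.

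\medskip

(2) Suppose that $P\neq0$. Then $P\supseteq w^nL\supseteq(A\cap wB)^nL$ for some $n$. Since $L$ is maximal and $P$ is not, $P\supseteq A\cap wB$. By (H2), $Q/P$ has the left Artin--Rees property. As $U$ is essential, some power of $Q$ kills $N$ and so lies in $P$, a contradiction. Hence $P=0$, and $N$ is faithful.

Write $N=A/I$ and put $Y=B/LI$. The $w$-torsion submodule of $Y$ is killed by a power of $w$. Using (H3) as well, we can fix $n$ such that
\begin{equation}\label{deep}
w \textit{ acts injectively on } w^nY, \quad\textit{and}\quad K(w^nY)\subseteq\textstyle\bigcap_iw^iY.
\end{equation}
Since $N$ is faithful, $(w^nL+I)/I$ is non-zero, and so meets $U$. Choose $a\in w^nL$ with $0\neq a+I\in U$, and put $y=a+LI\in w^nY$.

From $Qa\subseteq I$ we get $LQy=0$. By Lemma \ref{basic}(2), $w^mzy=0$ for some $m$. Now (\ref{deep}) gives first $zy=0$ and then $y\in\bigcap_iw^iY$. By (\ref{AR}), $V:=By$ satisfies $wV=V$. The natural map $A/LI\to A/I$ takes $Ay=Dy$ onto a non-zero submodule of $U$. This submodule is killed by $L$, so $Q=L$.
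\end{proof}

\begin{corollary}\label{field}
Suppose that $A=k+Bz$. Then the following are equivalent.
\begin{enumerate}
\item[(1)] $A$ satisfies the left strong second layer condition.
\item[(2)] $A$ satisfies the left second layer condition.
\item[(3)] Every simple factor of $B/Bz$ is killed by $w$.
\end{enumerate}
\end{corollary}
\begin{proof}
Every module over $D=k$ is torsion free, so Proposition \ref{locate}(1) gives $(2)\Rightarrow(3)$. For $(3)\Rightarrow(1)$, take a simple factor of the module $V$ in Proposition \ref{locate}(2).
\end{proof}

Conjugation by $z$ in the quotient division ring of $B$ gives
\begin{equation}\label{conj} k+Bz \; \cong \; k+zB.\end{equation}
So, if (H3) also holds for right modules, then $k+Bz$ is Noetherian, and its right second layer condition is decided by the simple factors of $B/zB$.

\section{One-sided examples}\label{onesided}

In this section $B=R[\theta;\alpha]$ is either a ring $S$ as in Theorem \ref{old} or the quantum plane of Theorem \ref{thmA}. We take $w=X\theta$, $z\notin XB\cup\theta B$ and $A=k+Bz$. Then (H1) holds by \cite[Theorem 1.8.5]{McCR}. So does (H2), because $B/wB$ embeds in the commutative ring $k[\theta]\times R$.

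Hypothesis (H3) now says that $\dim_kK(Y)<\infty$ for all finitely generated $Y$. Such a module has a finite series in which each factor is killed by $X$, is killed by $\theta$, or is $w$-torsion free. In the first two cases $z$ acts as a non-zero element of $k[\theta]$ or of $R$, and its kernel is finite dimensional. Hence, on either side,
\begin{equation}\label{reduce}
\textit{it suffices to check {\rm (H3)} on finitely generated } B[w^{-1}]\textit{-modules.}
\end{equation}

\subsection{The connection with $(\diamond)$}\label{bridge}

\begin{theorem}\label{diamond}
Let $S$ be as in Theorem \ref{old}, and let $b$ and $c$ be irreducible elements of types {\bf (B)} and {\bf (C)}.
\begin{enumerate}
\item[(1)] $k+Scb$ is a Noetherian domain which fails the left second layer condition.
\item[(2)] It fails the right second layer condition if and only if $cb=b'c'$ for irreducible elements $b'$ and $c'$ of types {\bf (B)} and {\bf (C)}.
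\end{enumerate}
Hence $S$ fails right $(\diamond)$ if and only if one of the rings $k+Scb$ satisfies the second layer condition on one side only.
\end{theorem}
\begin{proof}
Let $E$ be the quotient field of $R$. The fixed field of $\alpha$ in $E$ is $k$. For otherwise $\alpha$ fixes some $0\neq f\in XR$; then the completion $k[[X]]$ is a finite module over the pointwise fixed subring $k[[f]]$, so that $\alpha$ has finite order.

Let $Y$ be a finitely generated module over $S[w^{-1}]=E[\theta^{\pm1};\alpha]$. Then $K(Y)$ is the space of homomorphisms from $S[w^{-1}]/S[w^{-1}]cb$ to the torsion submodule of $Y$. Both modules are finite dimensional over $E$. Homomorphisms which are linearly independent over the fixed field are linearly independent over $E$, by the usual shortest relation argument. So $\dim_kK(Y)<\infty$, and likewise on the right. Thus $\S$\ref{idealisers} applies on both sides.

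(1) The factor $S/Sb$ of $S/Scb$ is faithful and simple, by the left-hand form of \cite[Theorem 5.5(2)]{BCM2}. Apply Corollary \ref{field}.

(2) The right second layer condition fails exactly when $S/cbS$ has a faithful simple factor. If $cb=b'c'$ then $S/b'S$ is one. Conversely, let $yS$ be faithful and simple, with $ycb=0$. By \cite[Lemmas 3.2 and 4.3, Theorem 5.5(1)]{BCM2} it is a module over the principal ideal domain $E[\theta;\alpha]$, and $\mathrm{Ann}_S(y)=b'S$ with $b'$ of type {\bf (B)}. Hence $cb=b'c'$ with $c'\in S\setminus(XS\cup\theta S)$. By the Jordan--H\"older theorem $c'$ is irreducible in $E[\theta;\alpha]$, and so in $S$ by \cite[Lemma 4.2]{BCM2}. Modulo $XS$ it is a scalar multiple of $c$, so it has type {\bf (C)}.

The last assertion follows from Theorem \ref{old}.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{plane}
Now let $B$ be the quantum plane, so that $\theta X=qX\theta$. Put $c=\theta-X$, $b=1-X\theta$ and $z=cb$.

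\medskip

(1) Let $Y$ be a finitely generated $B[w^{-1}]$-module. The kernel of $b$ or $c$ on $Y$ is the space of vectors fixed by $u=X\theta$ or $u=\theta^{-1}X$ respectively. In both cases $B[w^{-1}]=\bigoplus_{i\in\Z}X^ik[u^{\pm1}]$ and $uX=q^{\pm1}Xu$. Let $y_1,\ldots,y_r$ be linearly independent fixed vectors. Then $X^iy_j$ is an eigenvector of $u$ with eigenvalue $q^{\pm i}$, so
\begin{equation}\label{indep}
\textit{the vectors } X^iy_j \quad (i\in\Z,\; 1\leq j\leq r) \textit{ are linearly independent.}
\end{equation}
Thus $\sum_jB[w^{-1}]y_j$ is direct, and $r$ is at most the uniform dimension of $Y$. So $b$, $c$ and hence $z$ have finite dimensional kernels. The same argument works on the right, with $X\theta^{-1}$ in place of $\theta^{-1}X$. Now (1) follows from (\ref{reduce}), (\ref{conj}) and Lemma \ref{basic}, as $D=k$ is affine.

\medskip

(2) The module $V=B[w^{-1}]/B[w^{-1}]b$ has basis $\{X^iv:i\in\Z\}$, where $v$ is the image of $1$, and $\theta X^iv=q^iX^{i-1}v$. The basis vectors have distinct $w$-eigenvalues and each generates $V$ over $B$. So $V$ is a simple $B$-module. As $zv=0$ and $wV\neq0$, the left second layer condition fails by Corollary \ref{field}.

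To obtain the right strong second layer condition we must show that
\begin{equation}\label{nofactor}
\textit{every simple factor of } B/zB \textit{ is killed by } w.
\end{equation}
Suppose that $V'=yB$ is simple, with $ycb=0$ and $V'w\neq0$. The normal elements $X$ and $\theta$ act bijectively on $V'$, so $V'$ is a $B[w^{-1}]$-module.

If $yc=0$ then $y\theta=yX$, so $yB$ is spanned by the $yX^i$ with $i\geq0$. By the right-hand form of (\ref{indep}) it does not contain $yX^{-1}$, which is absurd.

So $v':=yc$ is non-zero, and $v'b=0$. Then $\{v'X^i:i\in\Z\}$ is a basis of $V'$, and
$$v'X^ic \; = \; q^{1-i}v'X^{i-1}-v'X^{i+1}.$$
Write $y=\sum_{i=r}^s\lambda_iv'X^i$ with $\lambda_r\lambda_s\neq0$. Then both $v'X^{r-1}$ and $v'X^{s+1}$ occur in $yc$. This contradicts $yc=v'$, and proves (\ref{nofactor}).

\medskip

(3) Take $V$ as in (2) and $y\in V\setminus K(V)$. By (\ref{Lv}), $y$ generates $V$ over $A$ and is killed by an element of $1+L$. If $A\setminus L=k^\times(1+L)$ were a left Ore set, all of $V$ would be torsion for it. But its elements act on $K(V)\neq0$ as non-zero scalars. So $L$ is not left localisable, and hence lacks the left Artin--Rees property.

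By (\ref{conj}), it remains to prove the right Artin--Rees property for the ideal $L'=zB$ of $k+zB$. Let $I$ be a right ideal of this ring, $Y=B/IL'$ and $\mathfrak m=XB+\theta B$. The Rees ring of $\mathfrak m$ is generated by four elements which commute up to non-zero scalars. It is therefore Noetherian, and $\mathfrak m$ has the Artin--Rees property.

Since $K(Y)$ is finite dimensional, there is $n$ with $K(Y)\cap Y\mathfrak m^n\subseteq\bigcap_iY\mathfrak m^i$. Suppose that $0\neq y\in K(Y)\cap Y\mathfrak m^n$, and let $V'=\overline yB$ be a simple factor of $yB$. Then $V'\mathfrak m=V'$ by (\ref{AR}). By (\ref{nofactor}) one of $X$ and $\theta$ kills $V'$, and $\overline yz=0$ then shows that both kill $\overline y$. So $V'\mathfrak m=0$, a contradiction. Hence $K(Y)\cap Y\mathfrak m^n=0$. As $I/IL'\subseteq K(Y)$ and $L'\subseteq\mathfrak m$, we conclude that $I\cap(L')^n\subseteq IL'$. \qed

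\section{The strong second layer condition}\label{strong}

\subsection{The example}\label{example}
In this section $k$ has characteristic $0$. Let $\OO=k[x,t]$, and let $B$ be the algebra of operators on $\OO$ generated by $\OO$, $\vartheta=x\,\partial/\partial x$ and $\partial=\partial/\partial t$. With $A_1=k\langle t,\partial\rangle$ the Weyl algebra, $B$ is the skew polynomial ring $A_1[\vartheta][x;\alpha]$, where $\alpha$ fixes $A_1$ and $\alpha(\vartheta)=\vartheta-1$. It is an affine Noetherian domain of Gelfand--Kirillov dimension $4$. We take $w=x$. Then (H1) holds, since $B[x^{-1}]$ is a localisation of the second Weyl algebra. Put
$$g=1+xt,\qquad \pi=tg,\qquad z=(1+2xt)\vartheta-xt^2\partial,\qquad \eta=4x\vartheta+(1-2xt)\partial.$$
The polynomial $\pi$ is well known from work of Broughton \cite{Broughton}. What matters here is that its fibre $\pi=0$, and no other, has a component missing the line $x=0$.

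As derivations of $\OO$, $z$ and $\eta$ satisfy $z(\pi)=0$, $\eta(\pi)=1$ and $[z,\eta]=2xz$. So in $B$ we have
\begin{equation}\label{relations}
z\pi=\pi z,\qquad \eta\pi-\pi\eta=1,\qquad z\eta=(\eta+2x)z.
\end{equation}
The matrix expressing $z,\eta$ in terms of $\vartheta,\partial$ has determinant $1$. By induction on the order of an operator,
\begin{equation}\label{span}
B \; = \; \sum_{i\geq0}\OO\eta^i+Bz \; = \; \sum_{i\geq0}\eta^i\OO+Bz.
\end{equation}
Our example is
$$A \; := \; k\langle\pi,\eta\rangle+Bz.$$
By (\ref{relations}), $L=Bz$ is an ideal of $A$ and $D=A/L$ is a Weyl algebra. Modulo $xB$ we have $\pi\equiv t$, $\eta\equiv\partial$ and $z\equiv\vartheta$. Thus $A/(A\cap xB)=A_1[\vartheta]$ is a polynomial ring over a simple ring, and (H2) holds.

Let $\dagger$ be the anti-automorphism of $B$ which fixes $\OO$ and negates $\vartheta$ and $\partial$. One calculates that $z^\dagger=-z$ and $\eta^\dagger=-(\eta+2x)$. By (\ref{relations}), $A^\dagger=zAz^{-1}$, so
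\begin{equation}\label{op} A \; \cong \; A^{\mathrm{op}}.\end{equation}

\subsection{The kernel of $z$}

\begin{lemma}\label{divisible}
Let $V$ be a finitely generated $B$-module with $xV=V$.
\begin{enumerate}
\item[(1)] Every element of $K(V)$ is killed by a power of $g$, and hence by a power of $\pi$.
\item[(2)] $K(V)$ is a finitely generated $D$-module.
\end{enumerate}
\end{lemma}
\begin{proof}
For large $n$ the module $x^nV=V$ has no $x$-torsion, so $x$ acts bijectively on $V$.

(1) Let $y\in K(V)$. By (\ref{AR}), $y\in xBy$, so (\ref{span}) gives
\begin{equation}\label{selfrel} y \; = \; \sum_ixf_i\eta^iy, \qquad f_i\in\OO.\end{equation}
The action of $z$ extends by the Leibniz rule to $V_g=\OO[g^{-1}]\otimes_\OO V$. Let $\overline K$ and $\overline y$ be the images of $K(V)$ and $y$ in $V_g$. Put $u=x/g$. Then
$$g=1+\pi u,\qquad x=ug,\qquad t=\pi/g,\qquad z(u)=x.$$
So the operator $\xi=x^{-1}z$ on $V_g$ kills $\overline K$ and satisfies $\xi u-u\xi=1$. Applying powers of $\xi$ shows that the sum $\sum_{j\geq0}u^j\overline K$ is direct.

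For large $n$, all the elements $g^nxf_i$, and also $g^n-1$, lie in $uk[\pi,u]$. Since $\overline K$ is stable under $\pi$ and contains the image of each $\eta^iy$, multiplying (\ref{selfrel}) by $g^n$ yields $\overline y\in\sum_{j\geq1}u^j\overline K$. Hence $\overline y=0$, as required.

\medskip

(2) From $\eta\pi-\pi\eta=1$ we obtain, for $v\in V$ with $\pi v=0$,
\begin{equation}\label{weyl}
\pi^r\eta^rv=(-1)^rr!\,v, \qquad \pi^{r+1}\eta^rv=0 \qquad (r\geq0).
\end{equation}
By (1) and induction on the power of $\pi$ needed to kill an element, $K(V)$ is generated over $D$ by $K_0=\{y\in K(V):\pi y=0\}$. We show that $\dim_kK_0<\infty$.

Let $y\in K_0$. As $t$ kills $gy$, the element $g$ fixes $gy$, so $gy=0$ by (1). Hence $ty=-x^{-1}y$, and by (\ref{span}) the module $By$ is spanned by the vectors $\eta^ix^my$, for $i\geq0$ and $m\in\Z$. Moreover
$$\pi x^my=0,\qquad zx^my=m(1+2xt)x^my=-mx^my.$$
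Let $y_1,\ldots,y_r\in K_0$ be linearly independent. Comparing $z$-eigenvalues shows that the $x^my_j$ are linearly independent, and then (\ref{weyl}) shows that the $\eta^ix^my_j$ are too. So $\sum_jBy_j$ is direct, and $r$ is at most the uniform dimension of $V$.
\end{proof}

\begin{lemma}\label{H3}
Hypothesis {\rm (H3)} holds.
\end{lemma}
\begin{proof}
Let $Y$ be a finitely generated $B$-module and put $Y_n=x^nY/x^{n+1}Y$. This is a finitely generated $A_1[\vartheta]$-module on which $z$ acts as the central element $\vartheta$. So $K(Y_n)$ is a Noetherian $D$-module, and $\vartheta$ has only finitely many eigenvalues on $Y_n$.

Fix $m$ such that $x$ acts injectively on $x^mY$. Multiplication by $x^i$ is a bijection $Y_m\to Y_{m+i}$, and $\vartheta x^i=x^i(\vartheta+i)$. Hence $K(Y_n)=0$ for all large $n$. By left exactness, $K(x^nY)=K(V)$ for all large $n$, where $V=\bigcap_ix^iY$. Now $xV=V$ by (\ref{AR}), so $K(V)$ is Noetherian by Lemma \ref{divisible}(2). Finally, $K(Y)/K(x^nY)$ has a finite series whose factors embed in $K(Y_0),\ldots,K(Y_{n-1})$.
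\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Since $D$ is affine, Lemmas \ref{basic} and \ref{H3} and (\ref{op}) show that $A$ is an affine Noetherian domain of Gelfand--Kirillov dimension $4$. By (\ref{op}) we need only consider left modules.

Let $U$ be the first layer of an undesirable $A$-module. By Proposition \ref{locate}(2) and Lemma \ref{divisible}(1), $U$ has annihilator $L$ and contains a non-zero element killed by a power of $\pi$. So $U$ is not torsion free over the domain $A/L$. Thus the second layer condition holds.

Let $y\neq0$ be the image of $\pi^{-1}$ in the $B$-module $\OO[\pi^{-1}]/\OO[t^{-1}]$. Then $zy=0$ and $gy=0$. Hence $y=-xty$, so $xBy=By$. Any simple factor $V$ of $By$ therefore has $xV=V$ and $K(V)\neq0$. It is undesirable by Proposition \ref{locate}(1), so the strong second layer condition fails. \qed

\section{Localisations of free algebras}\label{free}

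We turn to Theorem \ref{main}, whose proof is independent of $\S\S$\ref{idealisers}--\ref{strong}. The results of this section are in the spirit of \cite{CS} and \cite[Chapter 5]{Schofield}; we prove them in the form we need. Let $F=k\langle Z\rangle$ be the free algebra on a set $Z$ of variables.

\subsection{Bordered matrices}

\begin{definition}\label{bordered}
Let $n\geq1$. An $n\times(n+1)$ matrix $\mu$ is \emph{left prime} over $F$ if it has rank $n$ and, whenever $\mu=\beta\mu'$ over $F$ with $\beta$ square, $\beta$ is invertible. A square matrix
$$\sigma \; = \; \begin{pmatrix}\mu\\ \mathbf e\end{pmatrix}$$
is \emph{row-bordered} if $\mu$ is left prime over the free algebra on the variables occurring in $\mu$, and $\mathbf e=(e_0,\ldots,e_n)$ is a row of distinct variables not occurring in $\mu$. \emph{Right prime} $(n+1)\times n$ matrices and \emph{column-bordered} matrices are defined symmetrically.
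\end{definition}

The subalgebra generated by a subset of $Z$ is a retract of $F$. So a matrix which is left prime over $F$ is left prime over the free algebra on its own variables. Note also that an injective renaming of variables takes bordered matrices to bordered matrices.

\begin{lemma}\label{atom}
Every row-bordered or column-bordered matrix over $F$ is an atom.
\end{lemma}
\begin{proof}
By symmetry we take $\sigma$ as in Definition \ref{bordered}. Let $F'$ be the free algebra on the variables in $\mu$, and let $Y$ be the set of remaining variables. Put $\Delta=\U(F')$ and $G=\Delta*k\langle Y\rangle$. Grading by degree in $Y$, we have
$$F \; = \; \bigoplus_{m\geq0}F'\otimes(kY\otimes F')^{\otimes m} \quad\subseteq\quad G \; = \; \bigoplus_{m\geq0}\Delta\otimes(kY\otimes\Delta)^{\otimes m}.$$

We first claim that, for a row $u$ over $\Delta$,
\begin{equation}\label{saturated}
\textit{if } u\mu \textit{ has entries in } F' \textit{ then so does } u.
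\end{equation}
Indeed, the matrix obtained by appending the row $u\mu$ to $\mu$ has rank $n$. By (F1) there are matrices over $F'$ with $\mu=\beta\mu'$ and $u\mu=p\mu'$, where $\beta$ is $n\times n$. Then $\beta$ is invertible over $F'$, so $u\mu=p\beta^{-1}\mu$ and $u=p\beta^{-1}$.

Column operations over $\Delta$ bring $\mu$ to the form $(I_n\;\;0)$. So, over $G$, $\sigma$ is stably associated to a non-zero homogeneous element of degree one. Such an element is an atom, since $G$ is a graded domain whose degree zero part is a division ring. By (F2), $\sigma$ is an atom over $G$. In particular it is full and not invertible over $F$.

Suppose that $\sigma=\beta\gamma$, with $\beta$ and $\gamma$ square over $F$. One of the factors is invertible over $G$. We show that its inverse has entries in $F$.

Suppose first that $\gamma$ is invertible over $G$, and let $v$ be a column of $\gamma^{-1}$. Then $\sigma v$ is a column of $\beta$, so $\sum_ie_iv_i\in F$. The decompositions above show that each $v_i\in F$.

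Suppose next that $\beta$ is invertible over $G$, and let $(u\;\;a)$ be a row of $\beta^{-1}$, with $a\in G$. Then
\begin{equation}\label{row} u\mu+a\mathbf e \quad\textit{has entries in } F.\end{equation}
Write $G=\widetilde G\otimes\Delta$ and $F=\widetilde F\otimes F'$, where $\widetilde G=k\oplus(G\otimes kY)$ contains $\widetilde F=k\oplus(F\otimes kY)$. If $a\notin F$, then for each $i$ there is a linear functional $\lambda$ on $\widetilde G$ which kills $\widetilde F$, is $1$ on $a\otimes e_i$, and is $0$ on $a\otimes e_j$ for $j\neq i$. Apply the right $\Delta$-linear map $\lambda\otimes1$ to (\ref{row}). It shows that the $i$th unit row lies in the row space of $\mu$ over $\Delta$. This cannot hold for all $n+1$ values of $i$. So $a\in F$, and $u\mu$ has entries in $F$.

Extend a basis of $\widetilde F$ to a basis $\{s\}$ of $\widetilde G$, and write $u=\sum_ss\otimes u_s$ with rows $u_s$ over $\Delta$. For $s\notin\widetilde F$ we get $u_s\mu=0$, so $u_s=0$. For $s\in\widetilde F$ the row $u_s$ has entries in $F'$, by (\ref{saturated}). Hence $u$ has entries in $F$.
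\end{proof}

\subsection{Inverting atoms}

\begin{lemma}\label{embeds}
Let $\Sigma$ be a set of atoms over $F$. Then $F_\Sigma$ is left and right hereditary, and the natural map $F_\Sigma\to\U(F)$ is injective.
\end{lemma}
\begin{proof}
With $R=k$, the sequence (\ref{standard}) is a free resolution of length one of an arbitrary module. The same applies on the right.

Let $u\tau^{-1}v$ be as in (F3), with $\tau$ of size $n$, and suppose that its image in $\U(F)$ is zero. Then $\left(\begin{smallmatrix}\tau&v\\u&0\end{smallmatrix}\right)$ has rank $n$. By (F1) there are $n\times n$ matrices $\beta,\gamma$, a row $p$ and a column $r$, all over $F$, with
$$\tau=\beta\gamma,\qquad v=\beta r,\qquad u=p\gamma,\qquad pr=0.$$
Now $\tau$ is a product of invertible matrices and atoms $I\oplus\sigma\oplus I$ with $\sigma\in\Sigma$. By (F2), every atomic factor of $\beta$ or $\gamma$ is stably associated to a member of $\Sigma$. Hence $\beta$ and $\gamma$ are invertible over $F_\Sigma$, and in that ring $u\tau^{-1}v=pr=0$.
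\end{proof}

\section{Links between comparable primes}\label{links}

\subsection{Differential algebras}\label{diff}
By a \emph{differential algebra} we mean an algebra $R$ with an algebra automorphism $\ep$ and a linear map $d$, such that
$$\ep^2=1,\qquad d^2=0,\qquad d\ep=-\ep d,\qquad d(ab)=d(a)b+\ep(a)d(b).$$
Then $\ker d$ is a subalgebra with ideal $d(R)$, and $H(R):=\ker d/d(R)$ is the \emph{homology algebra}. The triple $(R^{\mathrm{op}},\ep,\ep d)$ is again a differential algebra, whose differential has the same kernel and image. This lets us interchange left and right.

The element $\delta^2$ is central in the skew polynomial ring $R[\delta;\ep,d]$. Put
$$\Gamma_R \; := \; R[\delta;\ep,d]/\langle\delta^2\rangle \; = \; R\oplus R\delta \; = \; R\oplus\delta R.$$
A \emph{differential $R$-module} is a $\Gamma_R$-module. That is, it is an $R$-module $N$ with a linear map $\delta$ such that $\delta^2=0$ and
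\begin{equation}\label{leibniz} \delta(ay) \; = \; d(a)y+\ep(a)\delta(y) \qquad (a\in R,\; y\in N).\end{equation}
Its homology is $H(N)=\ker\delta/\delta N$. We call $N$ \emph{acyclic} if $H(N)=0$, and we call a map commuting with the differentials a \emph{quasi-isomorphism} if it is bijective on homology. Homology commutes with direct limits, and short exact sequences give long exact sequences in the usual way. Observe that
\begin{equation}\label{induced}
\Gamma_R\otimes_R- \textit{ is an exact functor, and } \Gamma_R\otimes_RM=M\oplus\delta M \textit{ is always acyclic.}
\end{equation}

We shall enlarge a differential algebra $R$ as follows. Let $W$ be a vector space with a basis made up of \emph{quadruples} $e,\overline e,f,\overline f$. Extend $\ep$ and $d$ to $R*k\langle W\rangle$ by letting $\ep$ interchange $e$ with $\overline e$ and $f$ with $\overline f$, and setting
\begin{equation}\label{quad} d(e)=f,\qquad d(\overline e)=-\overline f,\qquad d(f)=d(\overline f)=0.\end{equation}
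For an $\ep$-stable set $\Sigma$ of square matrices, we call $R'=(R*k\langle W\rangle)_\Sigma$ a \emph{standard extension} of $R$. It is a differential algebra. Indeed $\ep$ extends to $R'$, and so does $d$, because the homomorphism $a\mapsto\left(\begin{smallmatrix}\ep(a)&d(a)\\0&a\end{smallmatrix}\right)$ into triangular matrices over $R'$ inverts $\Sigma$. The required identities persist, since extensions of skew derivations to $R'$ are unique. Passing to opposite algebras preserves (\ref{quad}), after exchanging the names $f$ and $\overline f$.

If $N$ is a differential $R$-module, then $R'\otimes_RN=\Gamma_{R'}\otimes_{\Gamma_R}N$ is a differential $R'$-module, with $\delta(a\otimes y)=d(a)\otimes y+\ep(a)\otimes\delta(y)$.

\begin{lemma}\label{contract}
Let $R'$ be a standard extension of $R$, and let $N$ be a differential $R'$-module.
\begin{enumerate}
\item[(1)] The multiplication map $R'\otimes_RN\to N$ is a quasi-isomorphism.
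\item[(2)] If $N$ is projective as an $R'$-module, this map has a $\Gamma_{R'}$-linear section.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{resolution} the kernel is $M=R'\otimes W\otimes N$. Its differential is
$$\delta(a\otimes\omega\otimes y)=d(a)\otimes\omega\otimes y+\ep(a)\otimes d(\omega)\otimes y+\ep(a)\otimes\ep(\omega)\otimes\delta(y).$$
Define $h_0:W\to W$ by $h_0(f)=e$, $h_0(\overline f)=-\overline e$ and $h_0(e)=h_0(\overline e)=0$. Then $dh_0+h_0d=1$ and $h_0\ep=-\ep h_0$. So the map $h=\ep\otimes h_0\otimes1$ on $M$ satisfies
$$\delta h+h\delta=1, \qquad h(am)=\ep(a)h(m) \quad (a\in R',\; m\in M).$$
Thus $M$ is acyclic, which proves (1).

For (2), let $s$ be an $R'$-linear section. Then $c=\delta s-s\delta$ maps $N$ into $M$, and satisfies $c(ay)=\ep(a)c(y)$ and $\delta c=-c\delta$. Hence $s'=s-hc$ is an $R'$-linear section, and $\delta s'-s'\delta=c-(\delta h+h\delta)c=0$.
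\end{proof}

\subsection{Bordering preserves homology}
A standard extension can destroy homology: if $f$ becomes invertible then $1=d(ef^{-1})$. The next result shows that this does not happen for bordered matrices.

\begin{proposition}\label{unchanged}
Let the differential algebra $R$ be a subring of a division ring. Let $\mathcal M$ be a non-empty set of matrices over $R$, each $\mu\in\mathcal M$ being of size $n\times(n+1)$ and of rank $n$ over that division ring, for some $n=n(\mu)$. For each $\mu$ take $n+1$ new quadruples, and let $\mathbf e_\mu$ be the row of their first members. Let $R'$ be the standard extension obtained by adjoining all these quadruples and inverting the matrices
$$\sigma_\mu=\begin{pmatrix}\mu\\ \mathbf e_\mu\end{pmatrix},\qquad \ep(\sigma_\mu)=\begin{pmatrix}\ep(\mu)\\ \overline{\mathbf e}_\mu\end{pmatrix} \qquad (\mu\in\mathcal M).$$
Then $R\to R'$ is a quasi-isomorphism.
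\end{proposition}
\begin{proof}
We construct a differential $R'$-module with the same homology as $R$. Write $\Gamma=\Gamma_R$, and fix an infinite cardinal $\kappa\geq|R|$.

\medskip

\noindent{\bf Step 1: solving linear equations.} Let $N$ be a $\Gamma$-module, $\nu\in\mathcal M\cup\ep(\mathcal M)$ a matrix with $n$ rows, and $y\in N^n$ a column. To \emph{adjoin a solution} of $\nu v=y$ is to form the pushout $N'$ of the two maps
$$\Gamma^{1\times n}\to N,\quad \gamma\mapsto\gamma y, \qquad\qquad \Gamma^{1\times n}\to\Gamma^{1\times(n+1)},\quad \gamma\mapsto\gamma\nu.$$
The rows of $\nu$ are left linearly independent over $R$, and do not span $R^{1\times(n+1)}$. By (\ref{induced}), the second map is injective, with non-zero acyclic cokernel. So $N\to N'$ is an injective quasi-isomorphism. The same holds if we adjoin any set of solutions at once.

Put $N_0=R$, with $\delta=d$. Obtain $N_{i+1}$ from $N_i$ by adjoining $\kappa$ solutions of every equation $\nu v=y$ over $N_i$, and let $N=\bigcup_iN_i$. Then
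\begin{equation}\label{qi1} R\to N \textit{ is a quasi-isomorphism.}\end{equation}
Also $|N|\leq\kappa$, and each map $\nu:N^{n+1}\to N^n$ is surjective. The $\kappa$ solutions of $\nu v=0$ adjoined at the first stage generate distinct non-zero summands of a direct sum, so they are linearly independent. Hence $\dim_k\ker\nu=\kappa=\dim_kN$.

\medskip

\noindent{\bf Step 2: $N$ is a differential $R'$-module.} For each $\mu$, choose a $k$-linear map $N^{n+1}\to N$ which restricts to a bijection on $\ker\mu$. Let the entries of $\mathbf e_\mu$ act on $N$ as its components. Then $\sigma_\mu$ acts bijectively on $N^{n+1}$. In the same way, let the entries of $\overline{\mathbf e}_\mu$ act so that $\ep(\sigma_\mu)$ is bijective. Let the other members of each quadruple act as the operators
$$f=\delta e-\overline e\delta,\qquad \overline f=e\delta-\delta\overline e.$$
By the universal properties, $N$ is now an $R'$-module.

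These formulae give $\delta f=\overline f\delta$ and $\delta\overline f=f\delta$. So (\ref{leibniz}) holds for all four members of each quadruple, as well as for $a\in R$. The elements satisfying (\ref{leibniz}) form a subalgebra of $R'$. If an invertible matrix $\sigma$ has entries in this subalgebra, then
$$\delta\sigma^{-1} \; = \; \ep(\sigma)^{-1}\delta-\ep(\sigma)^{-1}d(\sigma)\sigma^{-1} \; = \; \ep(\sigma^{-1})\delta+d(\sigma^{-1}),$$
so $\sigma^{-1}$ does too. Therefore (\ref{leibniz}) holds for all $a\in R'$.

\medskip

\noindent{\bf Step 3: comparison.} The functor $R'\otimes_R-=\Gamma_{R'}\otimes_\Gamma-$ preserves direct sums, pushouts and direct limits. So $R'\otimes_RN$ is obtained from $R'$ by repeatedly adjoining solutions of equations $\nu v=y$, now over $\Gamma_{R'}$. The rows of each $\nu$ remain independent over $R'$, being rows of an invertible matrix. As in Step 1, $R'\to R'\otimes_RN$ is a quasi-isomorphism.

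By Step 2 and Lemma \ref{contract}(1), so is $R'\otimes_RN\to N$. The composite
$$R\longrightarrow R'\longrightarrow R'\otimes_RN\longrightarrow N$$
is the quasi-isomorphism (\ref{qi1}). Hence the first map is a quasi-isomorphism too.
\end{proof}

\subsection{A Noetherian algebra isomorphic to its homology}\label{construction}
Let $Z_0$ be a set of variables of cardinality $\max(|k|,\aleph_0)$. Give $F_0=k\langle Z_0\rangle$ the trivial structure $\ep=1$, $d=0$. We define free differential algebras $F_0\subseteq F_1\subseteq\cdots$ and sets $\Sigma_j$ of matrices over $F_{j+1}$.

For even $j$, let $\mathcal M_j$ be the set of all left prime matrices over $F_j$. Form $F_{j+1}$ by freely adjoining quadruples for these as in Proposition \ref{unchanged}, and put $\Sigma_j=\{\sigma_\mu,\ep(\sigma_\mu):\mu\in\mathcal M_j\}$. For odd $j$ do the same with the right prime matrices over $F_j$, bordering them by columns.

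The union $F=\bigcup_jF_j$ is free on a set $Z\supseteq Z_0$ with $|Z|=|Z_0|$. A bijection $Z\to Z_0$ gives an algebra isomorphism $\phi:F\to F_0\subseteq F$, which is not required to respect $\ep$ or $d$. Put
$$\Sigma \; := \; \bigcup_{m,j\geq0}\phi^m(\Sigma_j), \qquad T \; := \; F_\Sigma, \qquad C \; := \; (F_0)_{\phi(\Sigma)}.$$
Then $\phi$ induces an algebra isomorphism
\begin{equation}\label{selfsim} T \; \cong \; C.\end{equation}
Since $\Sigma=\phi(\Sigma)\cup\bigcup_j\Sigma_j$, the algebra $T$ is a standard extension of $C$, where $C$ has the trivial structure.

\begin{proposition}\label{T}
\begin{enumerate}
\item[(1)] $T$ is a hereditary Noetherian domain, and $d(T)\neq0$.
\item[(2)] The natural map $C\to H(T)$ is an isomorphism.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Every member of $\Sigma$ is bordered. By Lemmas \ref{atom} and \ref{embeds}, $T$ is hereditary and $F\subseteq T\subseteq\U(F)$. In particular $T$ is a domain and $d(T)\neq0$.

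Let $a\in\U(F)$. By (F3), $a=u\tau^{-1}v$, where $\tau$ is full and $u,\tau,v$ are matrices over $F_j$ for some even $j$. Consider the factorisations $(\tau\;\;{-v})=\beta\mu$ over $F_j$ with $\beta$ square. Each such $\beta$ is a left factor of $\tau$, so by (F2) we can choose one with the greatest number of atomic factors. Then $\mu$ is left prime over $F_j$.

The last column of $\sigma_\mu^{-1}$ is a non-zero column over $T$ killed by $\mu$. Write it as $\binom{r}{s}$ with $s\in T$. Then $\tau r=vs$, so $s\neq0$ and $as=ur\in T$. Hence $T$ is a right Ore domain with quotient ring $\U(F)$. Using odd $j$, it is also left Ore.

Let $I$ be a non-zero right ideal of $T$. It is projective, so it has a dual basis $(a_i,\psi_i)$. Each $\psi_i:I\to T$ is left multiplication by an element of $\U(F)$, so it is zero or injective. Almost all the $\psi_i$ vanish on any given element, so almost all are zero. Thus $I$ is finitely generated, and the same argument applies to left ideals.

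\medskip

(2) Let $T_j$ be the universal localisation of $F_j$ at $\phi(\Sigma)\cup\bigcup_{i<j}\Sigma_i$. Then $T_0=C$ and $T=\varinjlim T_j$. By Lemmas \ref{atom} and \ref{embeds}, $T_j$ is a subring of $\U(F_j)$. For even $j$, $T_{j+1}$ is the extension of $T_j$ described in Proposition \ref{unchanged}, with $\mathcal M=\mathcal M_j$. For odd $j$ the same is true of the opposite algebras. So every map $T_j\to T_{j+1}$ is a quasi-isomorphism, and hence so is $C\to T$. Finally, $H(C)=C$.
\end{proof}

\subsection{The ring of cycles}
Set
$$A \; := \; \ker d\subseteq T, \qquad \mathfrak q \; := \; d(T).$$
By Proposition \ref{T}(2), $C$ is a subalgebra of $A$ and $A=C\oplus\mathfrak q$. By (\ref{selfsim}), $C$ is a hereditary Noetherian domain.

\begin{lemma}\label{finite}
Let $Y$ be a left ideal of $T$ with $d(Y)\subseteq Y$. Then $H(Y)$ is a finitely generated $C$-module.
\end{lemma}
\begin{proof}
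The differential is $C$-linear, so $Y$ is the directed union of its finitely generated $d$-stable $C$-submodules $Y_0$. We claim that, for each of these,
\begin{equation}\label{unit} Y_0\to T\otimes_CY_0 \textit{ is a quasi-isomorphism.}\end{equation}
The analogous statement for a finitely generated projective $C$-module with zero differential follows from Proposition \ref{T}(2). Now consider
$$0\longrightarrow Y_0\cap A\longrightarrow Y_0\stackrel{d}{\longrightarrow}d(Y_0)\longrightarrow0.$$
The outer terms have zero differential. They are finitely generated and torsion free over $C$, and hence projective. So the sequence stays exact under $T\otimes_C-$, and the five lemma gives (\ref{unit}).

As $Y$ is a projective $T$-module, Lemma \ref{contract}(2) provides a $\Gamma_T$-linear section $Y\to T\otimes_CY$ of the multiplication map. The ring $\Gamma_T$ is Noetherian, so $Y$ is finitely presented over it. The section therefore factors through some $T\otimes_CY_0$. It follows that $H(T\otimes_CY_0)\to H(Y)$ is surjective. By (\ref{unit}), $H(Y)$ is an image of the finitely generated $C$-module $H(Y_0)$.
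\end{proof}

\begin{proposition}\label{cycles}
The ring $A$ is Noetherian, and $T$ is a finitely generated $A$-module on each side.
\end{proposition}
\begin{proof}
Let $I$ be a left ideal of $A$. Then $Y=TI$ equals $\sum_{i=1}^rTa_i$ for some $a_i\in I$. Since $d(a_i)=0$,
$$d(Y) \; = \; \sum_i\mathfrak qa_i \; \subseteq \; \sum_iAa_i \; \subseteq \; I.$$
So $Y$ is $d$-stable, and $I/d(Y)$ is a $C$-submodule of $H(Y)$. It is finitely generated by Lemma \ref{finite}. Lifts of its generators, together with the $a_i$, generate $I$. Thus $A$ is left Noetherian. The same argument applies to $T^{\mathrm{op}}$, which is a standard extension of $C^{\mathrm{op}}$, so $A$ is right Noetherian.

Finally, $d$ induces an isomorphism $T/A\cong\mathfrak q$ of right $A$-modules, and $\ep d$ induces one of left $A$-modules.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
(1) Propositions \ref{T} and \ref{cycles} give all that is needed, since $A/\mathfrak q\cong C\cong T$ by (\ref{selfsim}).

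\medskip

\noindent (2) We use a standard matrix construction to turn bimodules into links. Let $\psi:A\to T$ be a surjective homomorphism with kernel $\mathfrak q$, and write $\widehat a=\mathrm{diag}(a,\psi(a))\in M_2(T)$ for $a\in A$. With $t$ a central indeterminate, define
$$P \; := \; tM_2(T[t]),\qquad Q \; := \; \widehat{\mathfrak q}+P,\qquad \Lambda \; := \; \widehat A+P \; \subseteq \; M_2(T[t]).$$
The ring $T$ is a finitely generated $A$-module on each side, both through the inclusion and through $\psi$. So $M_2(T[t])$ is finitely generated on each side over the Noetherian subring $\widehat A[t]$ of $\Lambda$. Hence $\Lambda$ is Noetherian. It is prime, because it contains a non-zero ideal of the prime ring $M_2(T[t])$. Since $\Lambda/P\cong A$ and $\Lambda/Q\cong T$, the ideals $P\subsetneq Q$ are completely prime.

Let $I$ be the set of those elements of $P=P\cap Q$ whose $(1,2)$ entry is divisible by $t^2$. This is an ideal of $\Lambda$, and $P/I\cong T$. Here $A=\Lambda/P$ acts on the left through the inclusion and on the right through $\psi$. Therefore $PQ\subseteq I$, and $P/I$ is torsion free as a left $\Lambda/P$-module and as a right $\Lambda/Q$-module. That is, $P\link Q$. Using the $(2,1)$ entry instead gives $Q\link P$. \qed

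\medskip

The algebra $\Lambda$ cannot satisfy the second layer condition on both sides, and we do not claim that it is affine. In view of Theorem \ref{thmA} it is natural to ask:

\begin{question}
Can distinct comparable primes be linked in a Noetherian ring which satisfies the second layer condition on one side? Can they be linked in an affine Noetherian algebra?
\end{question}

\end{document}
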